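\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Exp}{\operatorname{Exp}}

\begin{document}

\title[Fischer decompositions of entire functions]{Fischer decompositions for entire functions of arbitrary growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a nonconstant polynomial on $\C^d$ with leading term $P_k$. We show that every entire function $f$ can be written in exactly one way as $f=P\cdot q+r$, with $q,r$ entire and $P_k^*(D)r=0$, and that the orders of $q$ and $r$ do not exceed the order of $f$. This removes the restriction on the order from the existence and uniqueness theorems of Aldaz and Render.

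We also prove H. S. Shapiro's conjecture that $P$ and $P^*(D)$ always form a Fischer pair for the entire functions, and we solve the mixed Cauchy problem of Ebenfelt and Shapiro with arbitrary lower order terms.
\end{abstract}

\maketitle

\section{Introduction}

We write $\cP(\C^d)$ for the complex polynomials in $z=(z_1,\dots,z_d)$, $\cP_m(\C^d)$ for those that are homogeneous of degree $m$, and $E(\C^d)$ for the entire functions. For a polynomial $P$, the polynomial with conjugate coefficients is $P^*$, and $P(D)$ is the result of substituting $\partial/\partial z_j$ for $z_j$. If $P$ has degree $k\ge1$, its homogeneous expansion is
\[
P=P_k+P_{k-1}+\cdots+P_0,
\]
and $P_k$ is its \emph{leading term}. We put $M(f,R)=\max_{|z|\le R}|f(z)|$.

By a theorem of Fischer, each polynomial $f$ has a unique decomposition
\begin{equation}\label{fischer}
f=P\cdot q+r,\qquad P_k^*(D)r=0,
\end{equation}
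with polynomials $q=T_Pf$ and $r$. The study of such decompositions for entire functions goes back to D. J. Newman and H. S. Shapiro \cite{NeSh66}, \cite{Shap89}.

\begin{definition}
Two polynomials $P,Q$ form a \emph{Fischer pair} $(P,Q)$ for $E(\C^d)$ if every entire $f$ equals $P\cdot q+r$ for exactly one pair of entire functions $q,r$ with $Q(D)r=0$.
\end{definition}

Shapiro proved that $(P,P^*)$ is such a pair when $P$ is homogeneous \cite[Theorem 1]{Shap89}. Two extensions have been conjectured; see \cite[p. 517]{Shap89}, \cite{KhSh92} and the account in \cite{AlRe23}.

\vskip .2cm
\noindent\textbf{Conjecture I.} \emph{If $P_k$ is homogeneous and nonconstant, then $(P_k-1,P_k^*)$ is a Fischer pair for $E(\C^d)$.}

\vskip .2cm
\noindent\textbf{Conjecture II.} \emph{For every nonzero polynomial $P$, the pair $(P,P^*)$ is a Fischer pair for $E(\C^d)$.}
\vskip .2cm

D. Khavinson and Shapiro \cite[Theorem 3]{KhSh92} treated Conjecture I for the so-called amenable polynomials, in certain Banach spaces of entire functions, and with uniqueness as a hypothesis. The best general results known to us are due to J. M. Aldaz and H. Render. Suppose that $P_j=0$ for $\beta<j<k$, and that the apolar norm satisfies
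\begin{equation}\label{KS}
\|P_kf_m\|_a\ge C\,m^{\tau/2}\|f_m\|_a\qquad(f_m\in\cP_m(\C^d)).
\end{equation}
By \cite[Theorem 2]{AlRe23}, a decomposition (\ref{fischer}) exists for every entire $f$ whose order $\rho$ satisfies
\[
\rho\,(k-\tau)<2(k-\beta).
\]
Uniqueness is proved in \cite{AlRe24a}, in a range of orders that is sometimes smaller, and the best exponent $\tau$ is determined in \cite{AlRe24b}. For $d>1$ one has $\tau\le k-1$. So these results never reach the order $2k$, nor the order $2$ when $P_{k-1}\ne0$.

Our main result says that no hypothesis is needed. In particular, Conjecture I is true.

\begin{theorem}\label{main}
Let $P$ be a polynomial of degree $k\ge1$ on $\C^d$, with leading term $P_k$. For every entire function $f$ there are unique entire functions $q$ and $r$ such that
\[
f=P\cdot q+r\quad\text{and}\quad P_k^*(D)r=0 .
\]
Moreover, there is a constant $C=C(P)$ such that
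\[
M(q,R)\le M(f,CR)\qquad\text{for all }R\ge1 .
\]
Hence, if $f$ has order at most $\rho$, or has order $\rho$ and finite type, then $q$ and $r$ obey growth bounds of the same kind.
\end{theorem}

Regarding Conjecture II, A. Meril and A. Yger \cite{MeYg92} obtained uniqueness for $\deg P\le2$, and the full statement when in addition $d=2$. Binomials $1+z^\alpha$ are treated in \cite{ElNa12}. We prove the general case.

\begin{theorem}\label{shapiro}
For every nonzero polynomial $P$, the operator $F_P(q)=P^*(D)(Pq)$ is a bijection of $E(\C^d)$. Hence $(P,P^*)$ is a Fischer pair for $E(\C^d)$.
\end{theorem}

The problem dual to (\ref{fischer}) is the mixed Cauchy problem $L(P_kq)=f$, where
\begin{equation}\label{L}
L=P_k^*(D)+\sum_{|\alpha|<k}a_\alpha(z)D^\alpha .
\end{equation}
P. Ebenfelt and Shapiro \cite[Theorem 3.1.1]{EbSh96} solved it under (\ref{KS}) when $a_\alpha=0$ for $|\alpha|>(k+\tau)/2$; see also \cite{EbRe08}. This restriction can be dropped as well.

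\begin{theorem}\label{goursat}
Let $P_k\ne0$ be homogeneous of degree $k\ge1$. There is a $\theta=\theta(P_k)\in(0,1)$ with the following property. If $0<R\le\infty$, and $f$ and the $a_\alpha$ are holomorphic for $|z|<R$, then $L(P_kq)=f$ has a unique solution $q$ holomorphic for $|z|<\theta R$.
\end{theorem}

The proofs in \cite{AlRe23} and \cite{AlRe24a} iterate (\ref{KS}), and each iteration loses a power of the degree. We argue differently. Let $G$ be a solution of the dual problem, and consider a point $\zeta$ where a paraboloid touches $\log|G|$ from above. On a small scale, $G$ is governed by the Taylor expansion of the divisor at $\zeta$, and by that of the symbol of the operator at the slope $\zeta'$ of the paraboloid. We show that the point of contact can be chosen so that these two expansions, once normalized, have the same limit $Q$ (Proposition \ref{match}). A limit of $G$ is then divisible by $Q$, annihilated by $Q^*(D)$, and of Gaussian growth, so it must vanish. The choice of the point uses an ultrapower of $\R$, and therefore our constants are not effective.

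Several ingredients are classical. The positivity behind Lemma \ref{liouville} is that of Newman and Shapiro \cite{NeSh66}. Arguments at a point of contact are familiar from Wiman--Valiron theory \cite{Haym74} and from viscosity solutions \cite{CIL92}. Differentiating a polynomial until it vanishes to first order is the idea of maximal contact in the resolution of singularities \cite{Koll07}. The extension of embeddings by matching cuts comes from the model theory of real closed fields.

\section{Basic properties of the apolar inner product}

For $f=\sum c_\alpha z^\alpha$ and $g=\sum d_\alpha z^\alpha$ in $\cP(\C^d)$, the apolar inner product is
\[
\langle f,g\rangle_a=\sum_\alpha\alpha!\,c_\alpha\overline{d_\alpha}
=\frac1{\pi^d}\int_{\C^d}f\,\overline g\,e^{-|z|^2}dz .
\]
The second equality is Bargmann's \cite{Barg61}, and $dz$ is Lebesgue measure. For every polynomial $Q$,
\begin{equation}\label{adjoint}
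\langle Qf,g\rangle_a=\langle f,Q^*(D)g\rangle_a,\qquad
\langle Q^*(D)f,g\rangle_a=\langle f,Qg\rangle_a .
\end{equation}
In particular, $P_k^*(D)$ maps $P_k\cdot\cP_m(\C^d)$ bijectively onto $\cP_m(\C^d)$. The completion of $\cP(\C^d)$ is the Bargmann space $\mathcal F$ of entire functions, in which $|f(z)|\le\|f\|_ae^{|z|^2/2}$.

We write $\|f\|=M(f,1)$, and $f_m$ for the homogeneous part of degree $m$ of a power series $f$. The Cauchy--Schwarz inequality and integration in polar coordinates give
\begin{equation}\label{norms}
m!\,\|f_m\|^2\le\|f_m\|_a^2\le d^m\,m!\,\|f_m\|^2 .
\end{equation}
Let $\Exp$ be the space of entire functions of exponential type, that is, those with $\|g_m\|\le C^{m+1}/m!$ for some $C$. By (\ref{norms}), the series $\sum_m\langle f_m,g_m\rangle_a$ converges absolutely for $f\in E(\C^d)$ and $g\in\Exp$. This pairing identifies $\Exp$ with the dual of the Fr\'echet space $E(\C^d)$, and (\ref{adjoint}) remains valid for it. The Hermitian product of $\C^d$ is $\langle w,z\rangle=\sum w_j\overline{z_j}$.

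The next lemma is a version of Malgrange's division inequality, cf. \cite[Section 7.3]{Horm83}.

\begin{lemma}\label{division}
There is a $C=C(k,d)$ such that for all polynomials $Q$ of degree at most $k$, all entire $v$, and all $\alpha$ and $z$,
\begin{align}
|D^\alpha Q(z)\,v(z)|&\le C\max_{|w-z|\le1}|Q(w)v(w)|,\label{div1}\\
|D^\alpha Q(z)\,v(z)|^2e^{-|z|^2}&\le C\int_{|w-z|\le2}|Q(w)v(w)|^2e^{-|w|^2}dw.\label{div2}
\end{align}
\end{lemma}

\begin{proof}
For (\ref{div1}) we may assume that $z=0$ and $\max_\alpha|D^\alpha Q(0)|=1$. Each such $Q$ is free of zeros on some circle $\{e^{i\vartheta}\zeta\}$ with $|\zeta|\le1$, and the same circle serves for nearby polynomials. By compactness, the circle can be chosen so that $|Q|\ge c(k,d)>0$ on it. Now apply the maximum principle to $v$ on the disc that it bounds. To get (\ref{div2}), apply (\ref{div1}) to $v(w)e^{-\langle w,z\rangle}$ and use the submean value inequality.
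\end{proof}

\begin{lemma}\label{liouville}
Let $Q\ne0$ be a polynomial of degree at most $k$.

1) If $v$ is entire, $H=Qv$ satisfies $|H(w)|\le Ce^{|w|^2/2}$, and $Q^*(D)H=0$, then $H=0$.

2) Let $Q_j\to Q$ and $S_j\to Q$ be polynomials of degree at most $k$. Let $H_j$ be entire and divisible by $Q_j$, with $|H_j(0)|=1$ and $|H_j(w)|\le\exp(|w|^2/2+o(1))$ locally uniformly. Then $S_j^*(D)H_j$ does not tend to $0$ locally uniformly.
\end{lemma}

\begin{proof}
1) For $0<\delta\le1$ let $\chi(w)=\exp(-\delta\sqrt{1+|w|^2})$ and $d\nu=\chi e^{-|w|^2}dw$. The constants below do not depend on $\delta$. We have $|D^\alpha\chi|\le C\delta\chi$ for $1\le|\alpha|\le k$. Since $\chi$ changes by a bounded factor on balls of radius $2$, (\ref{div2}) gives
\[
\int|(D^\alpha Q)v|^2d\nu\le C\int|H|^2d\nu<\infty .
\]
By (\ref{div2}) and the Cauchy estimates, $v$ and the derivatives of $H$ are bounded by polynomial multiples of $e^{|w|^2/2}$. So we may integrate by parts, and since $D$ annihilates antiholomorphic functions,
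\[
0=\int (Q^*(D)H)\,\overline v\,d\nu
=\sum_\alpha\frac1{\alpha!}\int H\,\overline{(D^\alpha Q)v}\,\big((-D)^\alpha\chi\big)e^{-|w|^2}dw .
\]
The term with $\alpha=0$ is $\int|H|^2d\nu$. By the Cauchy--Schwarz inequality the others add up to at most $C\delta\int|H|^2d\nu$ in modulus. Taking $\delta$ small, we get $H=0$.

2) By (\ref{div1}) the functions $H_j/Q_j$ are locally bounded. So a subsequence of $H_j$ converges to a multiple $H$ of $Q$ with $|H(0)|=1$ and $|H(w)|\le e^{|w|^2/2}$. By 1), $Q^*(D)H\ne0$.
\end{proof}

\section{Matching the divisor with the symbol}\label{secmatch}

For a polynomial $P$ of degree $k$ and $t>0$, put
\[
P^{[t]}(z)=t^kP(z/t)=P_k(z)+tP_{k-1}(z)+\cdots+t^kP_0 .
\]
The following proposition is the only result of this section and the next that is used later.

\begin{proposition}\label{match}
Let $P$ have degree $k\ge1$, and let $h_j,\sigma_j,t_j$ be positive numbers tending to $0$, with $\sigma_j\le t_j$. Let $u_j:\C^d\to[-\infty,\infty)$ be upper semicontinuous. Suppose that $|p_j|\le1$, $u_j(p_j)=0$, and
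\[
u_j(z)\le\tfrac12\big(|z|^2-|p_j|^2\big)+o(1)
\]
locally uniformly in $z$. Then, along a subsequence, there are points $\zeta_j,\zeta_j'\in\C^d$, positive numbers $r_j,r_j',\gamma_j,\gamma_j'$ and a polynomial $Q\ne0$ such that:

a) $\zeta_j-p_j$, $\zeta_j'-p_j$, $r_j$ and $r_j'$ tend to $0$, $r_jr_j'=h_j$, and $\liminf u_j(\zeta_j)\ge0$.

b) Locally uniformly in $w$,
\[
u_j(\zeta_j+r_jw)\le u_j(\zeta_j)+r_j\operatorname{Re}\langle w,\zeta_j'\rangle+h_j\big(\tfrac12|w|^2+o(1)\big).
\]

c) $P^{[\sigma_j]}(\zeta_j+r_jw)/\gamma_j\to Q(w)$ and $P^{[t_j]}(\zeta_j'+r_j'w)/\gamma_j'\to Q(w)$.

d) $h_j^k/\gamma_j'\to0$. If $\sigma_j\le h_j^k$ for all $j$, then also $t_j/\gamma_j'\to0$.
\end{proposition}

The proof takes place in the ultrapower $\RR$ of $\R$ with respect to a free ultrafilter on $\N$. This is a real closed field containing $\R$, whose elements we call \emph{standard}. Sets and functions given by sequences of ordinary ones are called \emph{internal}. We use two basic facts, cf. \cite{Gold98}. By \emph{transfer}, first order statements about ordinary sets and functions hold for internal ones. By \emph{saturation}, countably many internal conditions can be satisfied simultaneously whenever every finite number of them can.

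Until the end of Section \ref{seccontact}, the relations $x=O(y)$, $x=o(y)$ and $x\asymp y$ mean respectively that $x/y$ is finite, that it is infinitesimal, and that it is finite but not infinitesimal. We write $x\approx y$ if $x-y=o(1)$, and $x\sim y$ if $x/y\approx1$. For vectors and polynomials, $\approx$ is understood coefficientwise. Degrees are always standard.

Let $F$ be a countable subfield of $\RR$ and let $\phi:F\to\RR$ be an order preserving field homomorphism. Since $\phi$ fixes the rationals, it preserves the five relations above, and $\phi(x)\approx x$ for finite $x$. We write $g^\phi$ for the polynomial obtained by applying $\phi$ to the coefficients of $g$. The function
\[
\Lambda(x)=\phi(x)/x\qquad(x\in F,\ x>0)
\]
is multiplicative, and $\Lambda(x)\sim\Lambda(y)$ whenever $x\asymp y$.

\begin{definition}
We call $\phi$ \emph{expanding} if $\Lambda(x)\ge1-o(1)$ for every positive infinitesimal $x\in F$.
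\end{definition}

For an expanding $\phi$ we have
\begin{equation}\label{mono}
\Lambda(y)\le(1+o(1))\Lambda(x)\qquad\text{if }0<x\le y .
\end{equation}
The elements of $\RR$ algebraic over $F$ form a countable real closed field, and $\phi$ extends to it \cite[Chapter XI]{Lang02}. If $y>0$ is such an element, two terms of its minimal equation have the same order of magnitude, so $y^l\asymp x$ for some $x\in F$ and $l\ge1$. Hence the extension is again expanding. From now on, \emph{the domain of an expanding map is taken to be real closed}.

A \emph{gauge} for $\phi$ is a positive internal function $\omega$ on $\{s\in\RR:s>0\}$ such that $\omega(s)$ is nondecreasing, $\omega(s)/s$ is nonincreasing, and $\omega(x)\sim\phi(x)$ for all positive $x\in F$. The first two properties make $\omega$ continuous.

\begin{lemma}\label{extend}
Let $\phi$ be expanding, with domain $F$. Then $\phi$ has a gauge, and for any gauge $\omega$ the following hold.

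1) Let $\xi,\xi'\in\RR^l$. Suppose that for each nonzero $g\in F[x_1,\dots,x_l]$ there is a positive $\gamma\in F$ with
\[
g(\xi)/\gamma\approx g^\phi(\xi')/\phi(\gamma)\asymp1 .
\]
Then $\phi$ has an expanding extension that maps $\xi$ to $\xi'$ and still has $\omega$ as a gauge.

2) For each positive $s\in\RR$, there is an expanding extension of $\phi$ whose domain contains an $r>0$ with $r\asymp s$ and $\Lambda(r)\sim\omega(s)/s$.
\end{lemma}

\begin{proof}
For a finite set $S$ of positive elements of $F$, the function
\[
s\mapsto\max_{x\in S}\ \phi(x)\min(1,s/x)
\]
has both monotonicity properties. By (\ref{mono}), its value at each $y\in S$ is $\sim\phi(y)$. Saturation gives a gauge. Note that
\begin{equation}\label{gaugeval}
\omega(s)/s\sim\Lambda(x)\qquad\text{if }s\asymp x\in F,
\end{equation}
because $s$ lies between two positive rational multiples of $x$.

1) The numbers $g(\xi)$ and $g^\phi(\xi')$ are nonzero and have the same sign. So $\xi\mapsto\xi'$ defines an order preserving extension to $F(\xi)$, and then to its real closure. Every positive element of that field is $\asymp$ to an element of $F$. Hence the extension is expanding, and $\omega$ is a gauge for it by (\ref{gaugeval}).

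2) If $s\asymp x$ for some positive $x\in F$, take $r=x$. Otherwise let $s'=\omega(s)$. If $x\in F$ and $0<x<s$, then all rational multiples of $x$ are smaller than $s$, so $x=o(s)$ and $\phi(x)=o(s')$. Likewise $x>s$ implies $s=o(x)$ and $s'=o(\phi(x))$. Since $F$ contains the roots of its positive elements, each nonzero $g\in F[T]$ therefore has a term $cT^l$ with $g(s)\sim cs^l$ and $g^\phi(s')\sim\phi(c)s'^{\,l}$. So $s\mapsto s'$ defines an order preserving extension to $F(s)$.

A positive infinitesimal $y\in F(s)$ is either $\sim$ to an element of $F$, or $\sim(s/x)^l$ with $0<x\in F$ and $l$ a nonzero integer. In the second case
\[
\Lambda(y)\sim\Big(\frac{\omega(s)/s}{\omega(x)/x}\Big)^l\ge1,
\]
because $s<x$ when $l>0$ and $s>x$ when $l<0$. Thus the extension is expanding. Pass to the real closure and take $r=s$.
\end{proof}

\section{Points of contact}\label{seccontact}

Fix an internal upper semicontinuous function $u:\RR^n\to\RR\cup\{-\infty\}$ and a positive infinitesimal $h$.

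\begin{definition}
A \emph{contact} $\cC=(\phi,a,r,p,p')$ consists of an expanding map $\phi$ with domain $F$, a point $a\in F^n$, a finite positive $r\in F$, and finite points $p,p'\in\RR^n$. With $r'=\phi(r)$, we require:

\emph{(C1)} $(p-a)/r$ is finite, and $(p-a)/r\approx(p'-\phi(a))/r'$.

\emph{(C2)} $u(p+rw)\le u(p)+r\,p'\cdot w+rr'\big(\frac12|w|^2+o(1)\big)$ for all finite $w$.

\emph{(C3)} $u(p)\ge-o(1)$ and $h=O(rr')$.

\noindent The contact is \emph{terminal} if $rr'\asymp h$. A contact $(\phi_1,a_1,r_1,p_1,p_1')$ \emph{refines} $\cC$ if $\phi_1$ extends $\phi$, $r_1=O(r)$, $p_1-p=o(r)$ and $p_1'-p'=o(r')$.
\end{definition}

Refinement is reflexive and transitive. Let $g\ne0$ be a polynomial in $n$ variables over $F$, and let $\gamma\in F$ be the largest modulus of a coefficient of $w\mapsto g(a+rw)$. By (C1), there is a nonzero standard polynomial $g_\cC$ with
\begin{equation}\label{limitpol}
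\frac{g(p+rw)}{\gamma}\approx g_\cC(w)\approx\frac{g^\phi(p'+r'w)}{\phi(\gamma)} .
\end{equation}
The same holds when the coefficients of $g$ lie in $F+iF$. Let $\mu(g,\cC)$ be the order of vanishing of $g_\cC$ at $0$.

\begin{lemma}\label{mult}
1) If $\cC_1$ refines $\cC$, then $\mu(g,\cC_1)\le\mu(g,\cC)$. If both numbers equal $1$, the gradients of $g_\cC$ and $g_{\cC_1}$ at $0$ are proportional.

2) If $\mu(g,\cC)\ge1$, then $\mu(\partial^\alpha g,\cC)=1$ for some $\alpha$.
\end{lemma}

\begin{proof}
Put $\mu=\mu(g,\cC)$, and let $c_\alpha$ be the Taylor coefficients of $g(p+rw)/\gamma$ at the infinitesimal point $(p_1-p)/r$. They are infinitely close to the coefficients of $g_\cC$, so $c_\alpha\asymp1$ for some $|\alpha|=\mu$. The coefficients of $g(p_1+r_1w)/\gamma$ are $c_\alpha(r_1/r)^{|\alpha|}$, where $r_1/r$ is finite. Hence the largest order of magnitude among them occurs for some $|\alpha|\le\mu$, and 1) follows. For 2), choose $|\alpha|=\mu-1$ such that $\partial^\alpha(g_\cC)$ vanishes to order exactly $1$. Then $(\partial^\alpha g)_\cC$ is a multiple of $\partial^\alpha(g_\cC)$.
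\end{proof}

We also need the following consequence of the implicit function theorem, applied to the Lagrange multiplier equations. Let $G_0:\R^n\to\R^e$ be a polynomial map with $G_0(0)=0$ whose differential at $0$ has rank $e$. Let $\Pi$ be the orthogonal projection onto the normal space of $\{G_0=0\}$ at $0$. For $w$ near $0$, and $G$ of bounded degree near $G_0$, the set $\{G=0\}$ has a unique point $\pi_G(w)$ closest to $w$. This point and the function $\Delta_G(w)=\frac12|w-\pi_G(w)|^2$ depend smoothly on $(G,w)$, and
\begin{equation}\label{dist}
\nabla\Delta_G(w)=w-\pi_G(w),\qquad\operatorname{Hess}\Delta_{G_0}(0)=\Pi .
\end{equation}
When $e=0$, the zero set is the whole space and $\Delta_G=0$.

\begin{theorem}\label{terminal}
Every contact has a terminal refinement.
\end{theorem}

\begin{proof}
Suppose that $\cC_0$ has none.

\vskip .2cm
\emph{Step 1: minimal multiplicities.} We choose successive refinements $\cC_i=(\phi_i,a_i,r_i,p_i,p_i')$, with domains $F_i$. At each stage we pick a nonzero polynomial $g$ over $F_i$, and let $\cC_{i+1}$ minimize $\mu(g,\cdot)$ among all refinements of $\cC_i$. The fields are countable, so we can arrange that every nonzero polynomial over $F=\bigcup F_i$ is picked at some stage. The union $\phi$ of the $\phi_i$ is expanding. By Lemma \ref{mult}, each such $g$ has a number $\mu(g)$ with
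\begin{equation}\label{stable}
\mu(g,\cC)=\mu(g)\quad\text{for every refinement $\cC$ of $\cC_i$, once $i$ is large.}
\end{equation}

If $\mu(g)=1$, then $\nabla g_{\cC_i}(0)$ spans the same line in $\R^n$ for all large $i$. Let $N$ be the span of all these lines, let $e=\dim N$, and let $\Pi$ be the orthogonal projection onto $N$. Choose $g_1,\dots,g_e$ with $\mu(g_b)=1$ whose lines span $N$. Put
\[
W=\{g_1=\dots=g_e=0\},\qquad W'=\{g_1^\phi=\dots=g_e^\phi=0\}.
\]
Split the coordinates as $(x,y)$, with $e$ coordinates $y$, so that the subspace $\{y=0\}$ is complementary to $N$. Then
\begin{equation}\label{generic}
\mu(g)=0\qquad\text{for every nonzero }g\in F[x].
\end{equation}
Otherwise, by Lemma \ref{mult}, some derivative of $g$ would have $\mu=1$, and its line would lie both in $N$ and in $\{y=0\}$.

Let $\omega$ be a gauge for $\phi$, and define $s_0>0$ by $s_0\,\omega(s_0)=h$. No $\cC_i$ is terminal, so $s_0=o(r_i)$ for every $i$.

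\vskip .2cm
\emph{Step 2: a new point of contact.} Let $i$ be large and let $l\ge1$ be a standard integer. We claim that there are $c\in W$, $c'\in W'$ and $\zeta\in\RR^n$ such that, with
\[
s=\max(|\zeta-c|,s_0),\qquad s'=\omega(s),
\]
the following hold.

(i) $c-p_i=o(r_i)$, $c'-p_i'=o(r_i')$, $s=o(r_i)$, and $u(\zeta)\ge-o(1)$.

(ii) $\zeta-c$ lies in the span of $\nabla g_1(c),\dots,\nabla g_e(c)$.

(iii) Whenever $|z-c|\le ls$,
\[
u(z)\le u(\zeta)+c'\cdot(z-\zeta)+\frac{s'}{2s}\big(|z-c|^2-|\zeta-c|^2\big)+\frac{ss'}{l}.
\]

To prove this we rescale. Write $z=p_i+r_iw$ on the side of $W$, and $z'=p_i'+\omega(r_i)w'$ on the side of $W'$; recall that $\omega(r_i)\sim r_i'$. Replace $u$ by
\[
U(w)=\frac{u(p_i+r_iw)-u(p_i)-r_i\,p_i'\cdot w}{r_i\,\omega(r_i)},
\]
replace $\omega(s)$ by $\omega(r_is)/\omega(r_i)$, and replace $s_0$ by $s_0/r_i$. We keep the letters $W,W',\omega,s_0$. It suffices to prove the claim for $U$, with (i) replaced by the requirements that $c,c',s$ be infinitesimal and $U(\zeta)\ge-o(1)$.

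Now $U(0)=0$, and $U(w)\le\frac12|w|^2+o(1)$ for finite $w$. The number $s_0$ is infinitesimal. We have $\omega(1)=1$, and $\omega(s)\approx s$ for positive rational $s$. By monotonicity, $s\le\omega(s)\approx s$ on $(0,1]$.

By (\ref{limitpol}), $W$ and $W'$ are the zero sets of maps $G,G'\approx G_0$, where $G_0$ has components $(g_b)_{\cC_i}$. The normal space of $\{G_0=0\}$ at $0$ is $N$. Write $\pi,\Delta$ for $\pi_G,\Delta_G$, and $\pi',\Delta'$ for $\pi_{G'},\Delta_{G'}$. Put $\kappa=1+l^{-3}$ and
\[
\Theta(w)=\frac\kappa2|w|^2-\frac1\kappa\Delta'(\kappa w).
\]
By (\ref{dist}),
\begin{equation}\label{slope}
\nabla\Theta(w)=\pi'(\kappa w)\in W',
\end{equation}
and at infinitesimal points
\begin{equation}\label{hess}
\operatorname{Hess}\Theta\approx\kappa(I-\Pi),\qquad\operatorname{Hess}\Delta\approx\Pi .
\end{equation}
Define
\[
\lambda(s)=\frac{\omega(\max(s,s_0))}{\max(s,s_0)},\qquad
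\psi(\tau)=\int_0^{\sqrt{2\tau}}s\lambda(s)\,ds,\qquad
\Phi=\Theta+\kappa\,\psi\circ\Delta .
\]
The function $\psi$ is concave, since $\psi'(\tau)=\lambda(\sqrt{2\tau})$ is nonincreasing. Also $s\lambda(s)\approx s$ on $[0,1]$, so $\psi(\tau)\approx\tau$ on $[0,\frac12]$. Hence, near $0$, $\Phi$ is infinitely close to the standard function
\[
\frac\kappa2|w|^2-\frac1\kappa\Delta_{G_0}(\kappa w)+\kappa\Delta_{G_0}(w),
\]
which agrees with $\frac\kappa2|w|^2$ to second order at $0$. Choose a closed standard ball about $0$ on which this function exceeds $\frac12|w|^2$ for $w\ne0$.

By transfer, $U-\Phi$ attains its maximum over the ball at some point $\zeta$. Its value at $0$ is infinitesimal, while at any point that is not infinitesimal its value is below a negative standard number. Therefore $\zeta\approx0$ and $U(\zeta)\ge-o(1)$. Put
\[
c=\pi(\zeta)\in W,\qquad c'=\nabla\Theta(c).
\]
By (\ref{slope}), $c'\in W'$. The quantities $c,c',s$ are infinitesimal, and (ii) holds because $c$ is the point of $W$ closest to $\zeta$.

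It remains to check (iii). Let $\lambda_1=\psi'(\Delta(\zeta))=s'/s\ge1$ and $\Psi=\Theta+\kappa\lambda_1\Delta$. For $|w-c|\le ls$, the maximality of $\zeta$ and the concavity of $\psi$ give
\[
U(w)-U(\zeta)\le\Phi(w)-\Phi(\zeta)\le\Psi(w)-\Psi(\zeta).
\]
Since $\nabla\Psi(c)=c'$, Taylor's formula and (\ref{hess}) show that, for $|v|\le ls$,
\[
\Psi(c+v)=\Psi(c)+c'\cdot v+\frac\kappa2|(I-\Pi)v|^2+\frac{\kappa\lambda_1}2|\Pi v|^2+o(ss').
\]
The two quadratic terms add up to at most $\frac12\kappa\lambda_1|v|^2$, because $\lambda_1\ge1$. For $v=\zeta-c$ they add up to $\frac12\kappa\lambda_1|v|^2+o(ss')$, because (ii) gives $(I-\Pi)v=o(s)$. Thus
\[
U(w)-U(\zeta)\le c'\cdot(w-\zeta)+\frac{\kappa\lambda_1}2\big(|w-c|^2-|\zeta-c|^2\big)+o(ss').
\]
Replacing $\kappa$ by $1$ costs at most $ss'/(2l)$. This proves the claim.

\vskip .2cm
\emph{Step 3: a new contact.} We return to the original coordinates. The claim for $(i,l)$ implies the claim for smaller indices, and (i) is a countable conjunction of internal inequalities. By saturation, a single triple $c,c',\zeta$ satisfies (i)--(iii) for all $i$ and $l$.

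By (\ref{generic}), (\ref{limitpol}) and (i), the $x$-coordinates of $c$ and $c'$ satisfy the hypothesis of Lemma \ref{extend}, 1). So we may extend $\phi$ to map $x(c)$ to $x(c')$, keeping the gauge $\omega$.

The Jacobian of $(g_1,\dots,g_e)$ with respect to $y$ is nonzero at $c$, by the choice of coordinates. A nondegenerate solution of a polynomial system is algebraic over the field of its coefficients \cite[Chapter VIII, \S5]{Lang02}. Hence $y(c)$ is algebraic over $F(x(c))$, and $c$ lies in the domain of the extended $\phi$. The point $\phi(c)$ belongs to $W'$ and has the same $x$-coordinates as $c'$. Moreover, by (C1),
\[
\frac{\phi(c)-\phi(a_i)}{r_i'}\approx\frac{c-a_i}{r_i}\approx\frac{p_i-a_i}{r_i}\approx\frac{p_i'-\phi(a_i)}{r_i'},
\]
so $\phi(c)-p_i'=o(r_i')$. In the rescaled coordinates of Step 2, $W'$ is a graph over $x$ near $0$. Therefore $\phi(c)=c'$.

Extend $\phi$ once more by Lemma \ref{extend}, 2), obtaining $r\asymp s$ with $\phi(r)/r\sim s'/s$. Put
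\[
\zeta'=c'+\frac{s'}s(\zeta-c),\qquad\cC=(\phi,c,r,\zeta,\zeta').
\]
Then (C1) holds by the definition of $\zeta'$. By (iii), for $z-c=O(s)$,
\[
u(z)\le u(\zeta)+\zeta'\cdot(z-\zeta)+\frac{s'}{2s}|z-\zeta|^2+o(ss'),
\]
which gives (C2). Also (C3) holds, since $r\phi(r)\asymp ss'\ge h$. So $\cC$ is a contact. By (i), and since $s'\asymp\phi(r)=o(r_i')$, it refines every $\cC_i$.

By assumption $\cC$ is not terminal, so $s\ne s_0$ and $|\zeta-c|=s$. By (ii), $e\ge1$ and the unit vector $(\zeta-c)/s$ is infinitely close to $N$. Hence there is a $b$ for which
\[
\nabla g_b(c)\cdot(\zeta-c)\asymp s\,|\nabla g_b(c)| .
\]
Expand $g_b$ at $c$, where it vanishes. By (\ref{limitpol}) for a large $i$, its Taylor coefficients of order $m$ are $O(r_i^{1-m}|\nabla g_b(c)|)$, and $s=o(r_i)$. It follows that the constant term of $g_b(\zeta+rw)$ is $\asymp s|\nabla g_b(c)|$, and that all its coefficients are $O(s|\nabla g_b(c)|)$. Thus $\mu(g_b,\cC)=0$. This contradicts (\ref{stable}), since $\mu(g_b)=1$.
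\end{proof}

\begin{proof}[Proof of Proposition \ref{match}]
Identify $\C^d$ with $\R^{2d}$. The given sequences define an internal function $u$, a point $p$, and positive infinitesimals $h$ and $\sigma\le t$. Let $K\subset\R$ be the field generated by the real and imaginary parts of the coefficients of $P$. The sign of a polynomial over $K$ at a positive infinitesimal is the sign of its lowest coefficient. So there is an order preserving $\phi:K(\sigma)\to\RR$ that fixes $K$ and maps $\sigma$ to $t$.

A positive infinitesimal of $K(\sigma)$ is $\sim c\sigma^l$ with $c\in K$ and $l\ge1$, and there $\Lambda\sim(t/\sigma)^l\ge1$. Hence $\phi$ is expanding, and we extend it to the real closure. By hypothesis, $(\phi,0,1,p,p)$ is a contact. Let $(\phi_1,a,r,\zeta,\zeta')$ be a terminal refinement. Since $r\,\phi_1(r)\asymp h$, both $r$ and $r'=\phi_1(r)$ are infinitesimal, and therefore $h=o(r)$ and $h=o(r')$.

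Apply (\ref{limitpol}) to $g=P^{[\sigma]}$, for which $g^{\phi_1}=P^{[t]}$, and put $\gamma'=\phi_1(\gamma)$. Looking at the terms of degree $k$, we find $r^k=O(\gamma)$ and $r'^{\,k}=O(\gamma')$. So $h^k=o(\gamma)$ and $h^k=o(\gamma')$. If $\sigma\le h^k$, then $\sigma=o(\gamma)$, and applying $\phi_1$ gives $t=o(\gamma')$.

Finally multiply both $r$ and $r'$ by $\sqrt{h/(rr')}\asymp1$. This preserves (C2) and (\ref{limitpol}), up to a dilation of the limit polynomial, and it makes $rr'=h$. We have now obtained a)--d) in $\RR$. They amount to countably many relations, each valid on a set of indices belonging to the ultrafilter. A diagonal choice of indices gives the subsequence.
\end{proof}

\section{Estimates for the dual problem}

From here on, $o$ and $O$ refer to $j\to\infty$. With the data of Proposition \ref{match}, we attach to an entire function $G$ the function
\[
\widetilde G(w)=G(\zeta_j+r_jw)\,e^{-r_j\langle w,\zeta_j'\rangle/h_j}.
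\]
The exponential factor has modulus $e^{o(1/h_j)}$ on bounded sets. Since $h_j/r_j=r_j'$, this transformation turns $h_jD$ into $\overline{\zeta_j'}+r_j'D$. So for every polynomial $S$,
\begin{equation}\label{conj}
\big(S^*(h_jD)G\big)^{\sim}=S_j^*(D)\widetilde G,\qquad\text{where }S_j(w)=S(\zeta_j'+r_j'w).
\end{equation}

The next estimate takes the place of the bounds (\ref{KS}).

\begin{proposition}\label{key}
Let $P_k\ne0$ be homogeneous of degree $k\ge1$. There are $\varepsilon>0$, $A\ge1$ and $M_0\ge1$ with the following property. Let $M\ge M_0$ and $B\ge0$, and for $0\le m\le M$ let $G_m\in\cP_m(\C^d)$ be divisible by $P_k$. Suppose that
\begin{equation}\label{keyhyp}
|P_k^*(D/M)G_m(z)|\le\varepsilon\max_{l\le M,\ |\alpha|\le k}|(D/M)^\alpha G_l(z)|+B
\end{equation}
for all $m\le M$ and $|z|\le2$. Then $\max_m\|G_m\|\le A^MB$.
\end{proposition}

\begin{proof}
Suppose not. Then for each $j$ there are $M\ge j$, $G_m$ and $B$ that satisfy (\ref{keyhyp}) with $\varepsilon=t_j=1/j$, while $\max_m\|G_m\|>j^MB$. Put $h_j=1/M$ and $\Gamma(z)=\max_m|G_m(z)|$. The function $\Gamma(z)e^{-M|z|^2/2}$ attains its maximum at a point $p_j$ with $|p_j|\le1$, because $x^me^{-Mx^2/2}$ decreases for $x\ge1$ when $m\le M$. We normalize this maximum to be $1$. Then $B\le(\sqrt e/j)^M$.

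Apply Proposition \ref{match} to
\[
P=P_k,\qquad\sigma_j=\min(t_j,h_j^k),\qquad u_j=h_j\log\Gamma-\tfrac12|p_j|^2 .
\]
By a), $\Gamma(\zeta_j)\ge e^{-o(M)}$. Let $H_m=\widetilde{G}_m/\Gamma(\zeta_j)$. By b),
\[
\max_m|H_m(w)|\le\exp(\tfrac12|w|^2+o(1))
\]
locally uniformly. Choose $m=m_j$ with $|H_m(0)|=1$. This function is divisible by $P_k(\zeta_j+r_jw)/\gamma_j$, which tends to $Q$.

By the Cauchy estimates, the functions $(\overline{\zeta_j'}+r_j'D)^\alpha H_l$ with $|\alpha|\le k$ are bounded on bounded sets, uniformly in $j$ and $l$. Let $S_j(w)=P_k(\zeta_j'+r_j'w)$. Then (\ref{keyhyp}) and (\ref{conj}) give, on bounded sets,
\[
|S_j^*(D)H_{m_j}|\le O(t_j)+e^{o(M)}(\sqrt e/j)^M=O(t_j)+O(h_j^k).
\]
By d), the right hand side is $o(\gamma_j')$. Since $S_j/\gamma_j'\to Q$, this contradicts Lemma \ref{liouville}, 2).
\end{proof}

Let $L$ be as in (\ref{L}), and let $a_{\alpha,\nu}$ be the homogeneous part of degree $\nu$ of $a_\alpha$. For formal power series, the equation $Lg=f$ reads
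\begin{equation}\label{rec}
P_k^*(D)g_m+\sum_{|\alpha|<k}\sum_{\nu\ge0}a_{\alpha,\nu}D^\alpha g_{m-k+|\alpha|-\nu}=f_{m-k},
\end{equation}
where terms with a negative index are zero. All indices of $g$ in the double sum are smaller than $m$. So there is a unique formal solution $g$ divisible by $P_k$.

\begin{lemma}\label{formal}
Let $R>0$ and $K(R)=\sum_{\alpha,\nu}(2R)^\nu\|a_{\alpha,\nu}\|$. If $M\ge M_0$, $R\le M$ and $RK(R)\le\varepsilon M$, then
\[
\|g_M\|\le(2A)^MR^{k-M}\max_{m\le M}R^m\|f_m\| .
\]
\end{lemma}

\begin{proof}
Put $G_m=R^mg_m$. Multiplying (\ref{rec}) by $M^{-k}R^m$, we get
\begin{multline*}
P_k^*(D/M)G_m=M^{-k}R^mf_{m-k}\\
-\sum_{\alpha,\nu}\Big(\frac RM\Big)^{k-|\alpha|}R^\nu a_{\alpha,\nu}\,(D/M)^\alpha G_{m-k+|\alpha|-\nu}.
\end{multline*}
Hence (\ref{keyhyp}) holds with $B=2^MR^k\max_{m\le M}R^m\|f_m\|$, and Proposition \ref{key} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{goursat}]
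Uniqueness already holds for formal series. Let $g=P_kq$ be the formal solution, and fix $0<R_1<R/2$. Both $K(R_1)$ and $\sup_mR_1^m\|f_m\|$ are finite. By Lemma \ref{formal}, $\|g_M\|\le C(2A/R_1)^M$ for large $M$. By (\ref{div1}) with $|\alpha|=k$, we have $\|q_{M-k}\|\le C\,2^M\|g_M\|$. So $q$ converges for $|z|<R_1/(4A)$, and we may take $\theta=1/(8A)$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $\psi\in\cP_n(\C^d)$, and let $g$ be the formal solution of $P^*(D)g=\psi$ that is divisible by $P_k$. By (\ref{rec}), $g_m=0$ for $m<n+k$. The operator $L=P^*(D)$ has constant coefficients, so $K(R)$ does not depend on $R$. Thus there is a $t_0\in(0,1]$, depending only on $P$, such that Lemma \ref{formal} applies with $M=m\ge M_0$ and $R=t_0m$. It yields
\[
\|g_m\|\le(2A)^m(t_0m)^{k+n-m}\|\psi\| .
\]
Only finitely many pairs $(m,n)$ satisfy $n+k\le m<M_0$, and $g_m$ depends linearly on $\psi$. Hence there is a $C_1=C_1(P)\ge1$ with
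\begin{equation}\label{gm}
\|g_m\|\le C_1^m\,m^{n-m}\|\psi\|\qquad(m\ge1).
\end{equation}
In particular, $g\in\Exp$.

Suppose that $f=Pq+r$, where $q$ and $r$ are entire and $P_k^*(D)r=0$. Every $g_m$ is divisible by $P_k$, so $\langle r,g\rangle_a=0$ by (\ref{adjoint}). Therefore
\begin{equation}\label{duality}
\langle q,\psi\rangle_a=\langle q,P^*(D)g\rangle_a=\langle Pq,g\rangle_a=\langle f,g\rangle_a .
\end{equation}
Since $\psi$ is arbitrary, $f$ determines $q$, and hence $r$. This proves uniqueness.

For existence, first let $f=f_m$ be homogeneous of degree $m\ge1$. The polynomial $q=T_Pf_m$ has degree at most $m-k$, or is zero. Take $\psi=q_n$ in (\ref{duality}). By (\ref{norms}) and (\ref{gm}),
\[
n!\,\|q_n\|^2\le\|q_n\|_a^2=\langle f_m,g_m\rangle_a\le d^m\,m!\,C_1^m\,m^{n-m}\|f_m\|\,\|q_n\| .
\]
Using $m!\le m^m$ and $m^n/n!\le e^m$, we obtain $\|q_n\|\le C_2^m\|f_m\|$ with $C_2=deC_1$. Summing over $n<m$,
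\[
M(T_Pf_m,R)\le m\,(C_2R)^m\|f_m\|\qquad(R\ge1).
\]

Now let $f$ be entire. We have $T_Pf_0=0$, and $\|f_m\|\le(4C_2R)^{-m}M(f,4C_2R)$ by the Cauchy estimates. So the series $q=\sum_mT_Pf_m$ converges locally uniformly, and
\[
M(q,R)\le\sum_{m\ge1}m\,4^{-m}M(f,4C_2R)\le M(f,4C_2R)\qquad(R\ge1).
\]
The function $r=f-Pq$ is the locally uniform sum of the polynomials $f_m-P\,T_Pf_m$, each of which is annihilated by $P_k^*(D)$. Hence $P_k^*(D)r=0$. The statements on order and type follow from the bound for $q$. \qed

\section{Proof of Theorem \ref{shapiro}}

We may assume that $P$ has degree $k\ge1$. The main point is the following regularity result.

\begin{proposition}\label{regular}
Let $G$ be entire and divisible by $P$, with $|G(z)|\le Ce^{|z|^2/2}$. If $f=P^*(D)G$ belongs to $\Exp$, then so does $G$.
\end{proposition}

\begin{proof}
Put $U(R)=\log M(G,R)$, and suppose that $\limsup_{R\to\infty}U(R)/R=\infty$. We first find $R_j\to\infty$ and $\lambda_j\in(0,1]$ such that $\lambda_jR_j\to\infty$ and
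\begin{align}
U(R_j)&\ge\big(\tfrac12-o(1)\big)\lambda_jR_j^2,\label{peak1}\\
U(xR_j)&\le U(R_j)+\lambda_jR_j^2\big(\tfrac12(x^2-1)+o(1)\big),\label{peak2}
\end{align}
uniformly for bounded $x\ge0$.

Let $\eta=\limsup_{R\to\infty}2U(R)/R^2\in[0,1]$. If $\eta>0$, take $\lambda_j=\eta$ and any sequence $R_j\to\infty$ that realizes this upper limit.

If $\eta=0$, choose $\delta_j\in(0,1/j]$ so small that $U(R)-jR-\frac12\delta_jR^2$ takes a value larger than $j$. This function tends to $-\infty$ as $R\to\infty$, so it has a maximum, say at $R_j$. Then
\[
U(R_j)\ge j+jR_j+\tfrac12\delta_jR_j^2,
\]
which forces $R_j\to\infty$ and $j/R_j\to0$. Put $\lambda_j=j/R_j+\delta_j$. Then $\lambda_j\to0$, $\lambda_jR_j\ge j$, and (\ref{peak1}) holds. Inequality (\ref{peak2}) follows from the maximality of $R_j$ and from $x-1\le\frac12(x^2-1)$.

Now put
\[
G_j(z)=G(R_jz),\qquad h_j=\frac1{\lambda_jR_j^2},\qquad\sigma_j=\frac1{R_j},\qquad t_j=\frac1{\lambda_jR_j}.
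\]
These three numbers tend to $0$, and $\sigma_j\le t_j$ because $\lambda_j\le1$. The function $G_j$ is divisible by $P^{[\sigma_j]}$. Since $h_j/t_j=1/R_j$,
\begin{equation}\label{scaled}
\big(P^{[t_j]}\big)^*(h_jD)G_j(z)=t_j^kf(R_jz).
\end{equation}
On bounded sets the right hand side is at most $e^{O(R_j)}=e^{o(1/h_j)}$ in modulus.

Choose $p_j$ on the unit sphere with $\log|G_j(p_j)|=U(R_j)$. By (\ref{peak2}), Proposition \ref{match} applies to $u_j=h_j(\log|G_j|-U(R_j))$. By a) and (\ref{peak1}),
\[
|G_j(\zeta_j)|\ge\exp\big((\tfrac12-o(1))/h_j\big).
\]
Let $H_j=\widetilde G_j/G_j(\zeta_j)$. Then $H_j(0)=1$, and by b) we have $|H_j(w)|\le\exp(\frac12|w|^2+o(1))$ locally uniformly. By c), $H_j$ is divisible by a polynomial tending to $Q$.

Let $S_j(w)=P^{[t_j]}(\zeta_j'+r_j'w)$. By (\ref{conj}) and (\ref{scaled}), on bounded sets
\[
|S_j^*(D)H_j|\le\exp\big(-(\tfrac12-o(1))/h_j\big),
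\]
and this is $o(\gamma_j')$ by d). Since $S_j/\gamma_j'\to Q$, we have contradicted Lemma \ref{liouville}, 2).
\end{proof}

We show next that $F_P$ is a bijection of $\Exp$. It is injective there by Lemma \ref{liouville}, 1). For surjectivity we start from the Hilbert space solution, as in \cite{NeSh66}. Let $f\in\Exp\subset\mathcal F$, and let $X$ be the closure of $P\cdot\cP(\C^d)$ in $\mathcal F$. Integrating (\ref{div2}) with $|\alpha|=k$ gives
\[
\|\psi\|_a\le C\|P\psi\|_a\qquad(\psi\in\cP(\C^d)).
\]
So every element of $X$ is divisible by $P$, and $P\psi\mapsto\langle\psi,f\rangle_a$ extends to a bounded functional on $X$. Hence there is a $G=Pv\in X$ with $\langle G,P\psi\rangle_a=\langle f,\psi\rangle_a$ for all polynomials $\psi$. This means that $P^*(D)G=f$. By Proposition \ref{regular}, $G\in\Exp$, and then $v\in\Exp$ by (\ref{div1}). Thus $F_P(v)=f$.

By (\ref{adjoint}), the transpose of $F_P:E(\C^d)\to E(\C^d)$ is $F_P:\Exp\to\Exp$. The transpose is surjective, so $F_P$ is injective on $E(\C^d)$. A continuous linear map between Fr\'echet spaces is surjective if its transpose is injective and has weak$^*$ closed range \cite[Theorem 37.2]{Trev67}. Hence $F_P$ is also surjective on $E(\C^d)$.

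Finally, for entire $f$ and $q$, the function $r=f-Pq$ satisfies $P^*(D)r=0$ exactly when $F_P(q)=P^*(D)f$. This equation has one and only one entire solution, so $(P,P^*)$ is a Fischer pair for $E(\C^d)$. \qed

\end{document}
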